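\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\title{Absolutely continuous invariant probabilities in the exponential family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\ccc{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\eps{\varepsilon}
\newcommand\ochi{\overline{\chi}}
\DeclareMathOperator{\dist}{dist}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\begin{abstract}
Chaotic one-dimensional maps are often described by an absolutely continuous invariant probability measure. We show that no exponential map $z\mapsto\lambda e^z$, and no polynomial, has such a measure on its Julia set. Nothing is assumed about the singular orbits. The proof rests on two results. For every exponential map, the upper spherical Lyapunov exponent is non-positive almost everywhere. For every entire map with finitely many singular values, an absolutely continuous invariant probability on the Julia set has positive upper exponent. This settles two conjectures of Dobbs, once allowance is made for Siegel discs and attracting cycles.
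\end{abstract}
\maketitle

\section{Introduction}

By Jakobson's Theorem (\cite{Jak}), a positive measure set of real quadratic maps have an absolutely continuous invariant probability measure, or \emph{acip}. Rees (\cite{ReesRat}) proved the corresponding result for rational maps. The exponential family $z\mapsto\lambda e^z$, $\lambda\in\ccc\setminus\{0\}$, behaves differently. Dobbs (\cite{Dobbs}) showed that its Misiurewicz parameters, the usual starting points for such constructions, are density points of hyperbolic parameters. He conjectured that the family contains no map with an acip at all.

One exception has to be made. A cycle of Siegel discs carries an acip, obtained from area in the linearising coordinate. We prove that there is no other exception, and that the same is true of polynomials.

\begin{mainthm}
Let $f$ be an exponential map or a polynomial of degree at least two. Every acip of $f$ is carried by the cycles of Siegel discs of $f$. In particular, no acip gives positive mass to the Julia set, and $f$ has an acip if and only if it has a Siegel disc.
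\end{mainthm}

The singular value of the exponential map may be recurrent, may escape, or may have a dense orbit. For polynomials the theorem has content because Julia sets can have positive area (\cite{BC, AL}).

The Main Theorem follows from two opposing statements about Lyapunov exponents. Set
$$
|D_\sigma f^n(z)|:=\frac{1+|z|^2}{1+|f^n(z)|^2}\,|Df^n(z)|,\qquad
\ochi(z):=\limsup_{n\to\infty}\frac1n\log|D_\sigma f^n(z)|.
$$

\begin{thm}\label{thm:neg}
Let $f$ be an exponential map. Then $\ochi(z)\le0$ for Lebesgue almost every $z\in\ccc$. If Lebesgue measure is conservative for $f$, equality holds almost everywhere.
\end{thm}

This is the other conjecture of \cite{Dobbs}, where it was proved for Misiurewicz maps. It was formulated there as an equality, which fails when $f$ has an attracting cycle. The choice of metric matters: for Misiurewicz maps the Euclidean upper exponent is $+\infty$ almost everywhere (\cite{Dobbs}).

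The second statement is not specific to the exponential family. An entire map is of \emph{finite type} if it is not affine and has finitely many singular values. Polynomials of degree at least two and exponential maps are examples.

\begin{thm}\label{thm:pos}
Let $f$ be an entire map of finite type and let $\nu$ be an acip of $f$. Then $\ochi(z)>0$ for $\nu$-almost every $z$ in the Julia set.
\end{thm}

For $S$-unimodal maps of the interval, the analogous result is due to Blokh and Lyubich (\cite{BL}). We do not treat rational maps, nor Hubbard's question (see \cite{Dobbs}) of whether almost every exponential map is hyperbolic.

\bigskip

Acips were previously excluded for exponential maps under hypotheses on the orbit of $0$. For $z\mapsto e^z$, typical orbits accumulate only on that orbit and at infinity (\cite{Rees, Lyu}), and Hemke (\cite{Hemke}) extended this to maps whose asymptotic values escape quickly. Dobbs and Skorulski (\cite{DS}) and Kotus and \'Swi\c atek (\cite{KS}) dealt with bounded singular orbits. Their arguments show that return times are not integrable, using that orbits near $0$ stay near the post-singular set for a long time. That is false in general, and even escaping maps can be ergodic (\cite{CW}). For polynomials, Levin, Przytycki and Shen (\cite{LPS}) proved that $\ochi\le0$ almost everywhere on the Julia set.

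None of these results excludes an acip with zero exponent, carried for instance by a post-singular set of positive area. For germs, invariant sets of positive area around a Cremer point do exist (\cite{Biswas}), though P\'erez-Marco (\cite{PM2}) has shown that hedgehogs are uniquely ergodic. Lim (\cite{Lim1}) proved that neutral quadratic polynomials have post-critical sets of zero area. Closest to Theorem~\ref{thm:pos} is another result of Lim (\cite{Lim2}): if an entire map of finite type is injective on a forward-invariant subset of its Julia set, then it is conservative there and almost every point of that set is post-singular. We have to show that such a set cannot carry an acip. Like \cite{Lim2}, and also \cite{Pet, PRW}, we draw on the hyperbolic area method that Ye (\cite{Ye}) introduced for wandering domains.

\section{Global definitions}

Lebesgue measure is denoted by $m$, the unit disc by $\D$ and the Julia set by $J$. If $B$ is a disc, $aB$ is the concentric disc with $a$ times the radius. The letters $c,C$ denote positive constants which may change from line to line.

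Let $\Sigma$ be the set of finite singular values of $f$. We use the following classical facts about non-affine entire maps, for which see \cite{Berg, Ere}.
\begin{itemize}
\item The singular values of $f^n$ lie in $\bigcup_{j<n}f^j(\Sigma)$. If this set is finite, $f^n$ is a covering over its complement.
\item Each attracting fixed point attracts a singular value.
\item Repelling periodic points and escaping points accumulate at every point of $J$.
\item A periodic Fatou component is an attracting or parabolic basin, a Baker domain or a Siegel disc.
\end{itemize}

\section{Structure of the proof}

The following lemma links exponents and measures.

\begin{lem}\label{lem:guide}
Let $f$ be entire and let $\nu=h\,dm$ be an acip such that $\ochi\le0$ holds $\nu$-almost everywhere. There is a Borel set $E$ with $\nu(E)=1$ and $f(E)\subset E$ on which $f$ is injective, $0<h<\infty$ and
\begin{equation}\label{eq:h}
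h=(h\circ f)\,|Df|^2.
\end{equation}
\end{lem}
\begin{proof}
Invariance means that
\begin{equation}\label{eq:inv}
h(w)=\sum_{f(z)=w}h(z)\,|Df(z)|^{-2}
\end{equation}
for almost every $w$. So $\psi:=\log\big((h\circ f)|Df|^2/h\big)$ is non-negative $\nu$-almost everywhere. Its Birkhoff averages converge in $[0,\infty]$ to a function with the same integral. The $n$th average at $z$ is
$$
\frac1n\log\frac{h(f^n(z))\,|Df^n(z)|^2}{h(z)}.
$$
Almost every orbit returns infinitely often to a bounded set on which $h$ is bounded, so the limit is at most $2\ochi(z)\le0$. Hence \eqref{eq:h} holds $\nu$-almost everywhere. If \eqref{eq:h} holds at $z$ and \eqref{eq:inv} holds at $w=f(z)$, then $z$ is the only preimage of $w$ where $h>0$. Let $E$ consist of the points along whose orbits these identities hold and $0<h<\infty$.
\end{proof}

Sections~\ref{sec:follow} and~\ref{sec:neg} prove Theorem~\ref{thm:neg}. Suppose a small disc is mapped almost affinely onto a very large one. Most points of the large disc then go on to still larger discs, whatever the orbit of $0$ does, and their spherical derivative stops growing. A point with positive exponent would have to avoid this fate at very many scales. The passage to ever larger discs goes back to \cite{Rees, Lyu, McM, Dobbs}, and the last step is a mean porosity argument in the spirit of \cite{KR}.

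The proof of Theorem~\ref{thm:pos} is independent and begins in Section~\ref{sec:area}. We suppose that the set $E$ of Lemma~\ref{lem:guide} lies in $J$, and study the closest returns of a typical point $x$. A hyperbolic area estimate shows that the return maps are univalent on discs much larger than their displacements. Since $h$ is nearly constant near $x$, they are nearly isometries, as in the usual arguments about line fields (\cite{McMBook}). In Section~\ref{sec:trans} we show that they are in fact nearly translations. There we count attracting fixed points of the maps $f^n-a$, and we approximate flows by iterates of maps close to the identity, as in \cite{Nakai}.

In Section~\ref{sec:curves}, two consecutive returns are used to build a closed curve near the orbit of $x$, reminiscent of the quasi-invariant curves of P\'erez-Marco (see \cite{PM2}). Closed curves in the plane have intersection number zero, and this forces the translations to be nearly parallel. The curves therefore stay in a thin tube, and the maximum principle puts one side of the tube in the Fatou set. This is impossible at a density point of $J$.

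\section{Following the singular orbit}\label{sec:follow}

In this section and the next, $f(z)=\lambda e^z$. Write $z_j:=f^j(z)$ and
$$
D_j(z):=|Df^j(z)|=|z_1\cdots z_j|,\qquad S_j(z):=\sum_{0\le i<j}D_i(z).
$$
For $j\ge1$, set
$$
\rho_j(z):=D_j(z)/S_j(z),\qquad B_j(z):=B\big(z,1/(100S_j(z))\big).
$$
We often omit the argument $z$. From the definitions,
\begin{equation}\label{eq:rho}
\rho_j\le|z_j|,\qquad \rho_{j+1}=|z_{j+1}|\,\frac{\rho_j}{1+\rho_j}.
\end{equation}
The following distortion estimate is of a standard kind, compare \cite{Tsujii}.

\begin{lem}\label{lem:dist}
If $w\in\overline{B_j(z)}$ and $i\le j$, then $|\log(Df^i(w)/Df^i(z))|\le1/50$. In particular, $f^j$ is univalent on $B_j(z)$ and
$$
B(z_j,\rho_j/200)\subset f^j(B_j(z))\subset B(z_j,\rho_j/50).
$$
\end{lem}
\begin{proof}
The logarithm is $\sum_{l<i}(w_l-z_l)$, and by induction $|w_l-z_l|\le2D_l|w-z|$.
\end{proof}

Set $s_i:=S_i(0)$, so $s_0=0$ and $s_1=1$. For $j\ge1$, define
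$$
L_j(z):=\sup\{i\ge0:|z_{j+1}|s_i\le1/100\},\qquad j^+:=j+1+L_j(z),
$$
allowing the value $\infty$. By Lemma~\ref{lem:dist}, the point $z_{j+1}$ follows the orbit of $0$ for $L_j$ steps. Say that the time $j$ is \emph{$(M,t)$-clear} for $z$ if
$$
\big|\log(|z_{j+1}|s_i)\big|\ge t\qquad\text{for }1\le i\le M.
$$
This says that $z_j$ avoids $M$ vertical strips of width $2t$.

\begin{lem}\label{lem:block}
For $j<n\le j^+$,
\begin{equation}\label{eq:block}
S_j(1+\rho_j)\le S_n\le S_j(1+2\rho_j).
\end{equation}
Suppose moreover that $\rho_j\ge1$ and that $j$ is $(M,t)$-clear with $t\ge5$.
\begin{enumerate}[(i)]
\item If $j<n<j^+$ and $n\le j+M$, then $D_n\le2e^{-t}D_j$.
\item If $L_j<M$, then $|z_{j+1}|D_{L_j}(0)\ge e^t-1/100$ and $\rho_{j^+}\ge e^t/4$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $y=z_{j+1}$ and $L=L_j$. For $i\le L$ we have
$$
D_{j+1+i}=D_j|y|D_i(y),\qquad S_{j+1+i}=S_j+D_j+D_j|y|S_i(y),
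$$
and $D_i(y),S_i(y)$ agree with $D_i(0),s_i$ to within a factor $e^{1/50}$. This gives \eqref{eq:block}.

In (i), $n=j+1+i$ with $i+1\le\min(L,M)$. Then $|y|s_{i+1}\le1/100$, so clearness gives $|y|D_i(0)\le|y|s_{i+1}\le e^{-t}$. In (ii), $|y|s_{L+1}>1/100>e^{-t}$, so $|y|s_{L+1}\ge e^t$. It remains to note that $D_L(0)=s_{L+1}-s_L$ and $S_{j^+}\le3D_j$.
\end{proof}

Once $\rho_j$ is large, the spherical derivative typically stops growing.

\begin{lem}\label{lem:high}
For almost every $z$, the following holds for all large $N$. If $1\le j\le n\le N$ and $\rho_j\ge N^{10}$, then $D_n\le(1+|z_n|^2)S_j$.
\end{lem}
\begin{proof}
Let $Z_{N,j}$ be the set of $z$ in a given bounded set such that $\rho_j\ge N^{10}$ and $j$ is not $(N,\sqrt{\rho_j})$-clear. If $z\in Z_{N,j}$, then $f^j$ maps $Z_{N,j}\cap B_j(z)$ into $N$ vertical strips of width $4\sqrt{\rho_j(z)}$. By Lemma~\ref{lem:dist}, $Z_{N,j}$ has density at most $CN^{-4}$ in $B_j(z)$. Vitali's covering lemma gives $m(Z_{N,j})\le CN^{-4}$. By Borel--Cantelli, we may assume that $N$ is large and that every $j\le N$ with $\rho_j\ge N^{10}$ is $(N,\sqrt{\rho_j})$-clear.

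For such $j$, we claim that $D_n/(1+|z_n|^2)\le S_j/\rho_j$ whenever $j\le n\le N$. For $n=j$ this follows from \eqref{eq:rho}. For $j<n<j^+$, Lemma~\ref{lem:block}(i) gives $D_n\le2e^{-\sqrt{\rho_j}}\rho_jS_j\le S_j/\rho_j$. If $j^+\le N$, then $\rho_{j^+}\ge e^{\sqrt{\rho_j}}/4\ge3\rho_j^2$ and $S_{j^+}\le3\rho_jS_j$. Hence $S_{j^+}/\rho_{j^+}\le S_j/\rho_j$, and we continue inductively from $j^+$.
\end{proof}

Set $C_0:=10^8$. Call the time $j$ \emph{primed} for $z$ if $\rho_j\ge C_0(L_j+1)^2$.

\begin{lem}\label{lem:step}
Suppose $f$ has no attracting cycle. Let $j$ be primed for $z$ and put $\rho=\rho_j(z)$. There is a set $W\subset B_j(z)$ with $m(W)\ge c\,m(B_j(z))$ such that each $w\in W$ has a primed time $n$ with
$$
\rho_n(w)\ge\rho^2,\qquad 100S_j(z)\le S_n(w)\le\rho^2S_j(z).
$$
\end{lem}
\begin{proof}
By Lemma~\ref{lem:dist}, $f^{i+1}$ maps $B_{i+1}(0)$ into $B(0,2|f^{i+1}(0)|)$. Since there is no attracting cycle,
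\begin{equation}\label{eq:nosink}
|f^{i+1}(0)|\,s_{i+1}\ge1/200\qquad\text{for all }i\ge0.
\end{equation}

Put $L=L_j(z)$ and $t=\sqrt\rho$. The set $f^j(B_j(z))$ contains the square of side $\rho/300$ with lower left corner $z_j$. Consider the points $w\in B_j(z)$ with $w_j$ in this square. Since $\Re w_j\ge\Re z_j$, they satisfy $L':=L_j(w)\le L$. Discard those for which $j$ is not $(L+1,t)$-clear. This removes from the square vertical strips of total width at most $\rho/5000$. On each remaining vertical segment $L'$ is constant. Retain those $w$ for which
$$
|\arg(w_{j+1}Df^{L'}(0))|\le\pi/4,
$$
that is, a quarter of each period. The retained set $W$ has definite density in $B_j(z)$.

For $w\in W$, let $n=j+1+L'$. Lemma~\ref{lem:block} gives $\rho_n(w)\ge e^t/4\ge\rho^2$ and the bounds on $S_n(w)$. With Lemma~\ref{lem:dist} and the condition on the argument, it also gives $\Re(w_n-f^{L'}(0))\ge e^t/2$. Hence, by \eqref{eq:nosink},
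$$
|w_{n+1}|\,s_{L'+1}\ge\exp(e^t/2)/200>1/100.
$$
So $L_n(w)\le L'\le L$, and $n$ is primed.
\end{proof}

\begin{lem}\label{lem:holes}
Suppose $f$ has no attracting cycle and $N$ is large. Let $j$ be primed for $z$, with $\rho_j(z)<2N^{10}$. There is a set $W\subset2B_j(z)$ with $m(W)\ge(\log N)^{-C}m(B_j(z))$ such that each $w\in W$ has a time $n$ with
$$
\rho_n(w)\ge2N^{10},\qquad S_n(w)\le(2N^{10})^4S_j(z).
$$
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:step}, and call a resulting point finished if $\rho_n(w)\ge2N^{10}$. By Vitali's lemma, there are disjoint discs $B_n(w)$, centred at unfinished points, whose five-fold enlargements cover the unfinished points. Apply Lemma~\ref{lem:step} in each, keep the finished points as well, and repeat. Each round retains a definite proportion of the measure. The radii shrink by a factor of at least $100$, so we stay in $2B_j(z)$.

The value of $\rho$ is at least squared in each round, so all points are finished after $O(\log\log N)$ rounds. For the same reason, the product of the successive values of $\rho^2$ before finishing is at most $(2N^{10})^4$.
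\end{proof}

\section{Exponents are almost never positive}\label{sec:neg}

Fix $\eps>0$ and a disc $\Omega$. Let $A_N$ be the set of $z\in J\cap\Omega$ for which there is an $n\le N$ with
$$
S_n\ge e^{2\eps N}\qquad\text{and}\qquad\rho_j<N^{10}\ \text{ for }1\le j<n.
$$

\begin{prop}\label{prop:AN}
If $f$ has no attracting cycle, then $m(A_N)\le(\log N)^C/N$ for all large $N$.
\end{prop}
\begin{proof}
Put $\eta=\eps/20$. Choose $L_0$ so that
$$
\log(1+2C_0(L+1)^2)\le\eta(L+1)\qquad\text{for all }L\ge L_0.
$$
Set $\rho_*=C_0(L_0+1)^2$ and $L_1=\eta^{-1}\log(1+2\rho_*)$. Using \eqref{eq:rho}, choose $X$ so large that
\begin{itemize}
\item if $\Re z_j<-X$, then $L_j\ge L_0$;
\item if $\Re z_j>X$ and $\rho_j\ge\eta$, then $L_j=0$ and $\rho_{j+1}\ge C_0(L_1+1)^2$.
\end{itemize}
Call $j$ \emph{useful} if it is primed, or if $\eta\le\rho_j\le\rho_*$ and $|\Re z_j|\le X$.

We first count useful times. Let $z\in A_N$. Set $j_0=1$ and $j_{t+1}=j_t^+$, and let $j_0,\dots,j_r$ be the terms with $S_{j_t}<e^{\eps N}$. Then $j_r<N$ and $\rho_{j_t}<N^{10}$ for $t\le r$. By \eqref{eq:block},
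$$
\eps N\le\sum_{t\le r}\log(1+2\rho_{j_t}).
$$
Each term is at most $11\log N$. Consider a term with $t<r-1$ for which neither $j_t$ nor $j_{t+1}$ is useful. If $\rho_{j_t}<\eta$, the term is at most $2\eta$. If $L_{j_t}\ge L_0$, it is at most $\eta(L_{j_t}+1)$. Otherwise $\eta\le\rho_{j_t}\le\rho_*$ and $\Re z_{j_t}>X$. Then $j_{t+1}=j_t+1$, and since this time is not primed, $L_{j_{t+1}}>L_1$. In this case the term is at most $\eta L_{j_{t+1}}$.

As $\sum_{t<r}(L_{j_t}+1)\le N$, such terms add up to at most $4\eta N$. So at least $cN/\log N$ of $j_0,\dots,j_r$ are useful. After each useful time, $S$ grows by a factor of at least $1+\min(\eta,1)$. The useful times therefore give at least $cN/\log N$ distinct values of $\lfloor\log_2S_j\rfloor$.

Next we find a hole in $A_N$ at each of these useful times $j$. We claim that $4B_j(z)$ contains a set of density at least $(\log N)^{-C}$, each point $w$ of which has a time $n$ with
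\begin{equation}\label{eq:hole}
\rho_n(w)\ge2N^{10},\qquad S_n(w)\le N^CS_j(z).
\end{equation}
If $j$ is primed, this is Lemma~\ref{lem:holes}. Otherwise $f^j(B_j(z))$ contains $B(z_j,\eta/200)$, where $z_j\in J$ and $|\Re z_j|\le X$. By compactness and periodicity, there is a fixed finite set $Y$ of escaping points such that some $y\in B_j(z)$ has $y_j\in Y+2\pi i\Z$. By \eqref{eq:rho}, there is a fixed $l\ge1$ such that $j+l$ is primed for $y$, with $\rho_{j+l}(y)\le C$ and $S_{j+l}(y)\le CS_j(z)$. Applying Lemma~\ref{lem:holes} to $y$ proves the claim.

If $w$ satisfies \eqref{eq:hole}, then $\rho_n\ge N^{10}$ and $S_n<e^{2\eps N}$ throughout $B_n(w)$. So this disc misses $A_N$. Thus, for a suitable $C$, the sets
$$
W_i:=\{w:N^{-C}2^{-i}\le\dist(w,A_N)\le2^{-i}\},\qquad i\ge0,
$$
satisfy
$$
\sum_{i\ge0}\frac{m(W_i\cap B(z,2^{-i}))}{m(B(z,2^{-i}))}\ge\frac N{(\log N)^C}\qquad\text{for all }z\in A_N.
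$$
The integral of the left-hand side over $z\in\ccc$ is $\sum_im(W_i)$. This is $O(\log N)$, since the $W_i$ lie in a bounded set and each point belongs to $O(\log N)$ of them. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
On the Fatou set, $\ochi\le0$ by normality. If $f$ has an attracting cycle, then $m(J)=0$ (\cite{McM}). Otherwise, by Proposition~\ref{prop:AN} and Borel--Cantelli, almost every $z\in J\cap\Omega$ lies outside $A_N$ for all large $N$ which are powers of $2$.

Take such $z$ and $N$, and let $N/2<n\le N$. If $\rho_j<N^{10}$ for all $j\le n$, then $D_n=\rho_nS_n\le N^{10}e^{2\eps N}$. If not, the first $j$ with $\rho_j\ge N^{10}$ has $S_j<e^{2\eps N}$, and Lemma~\ref{lem:high} applies. Hence $\ochi(z)\le4\eps$ for almost every $z\in J\cap\Omega$. As $\eps$ and $\Omega$ are arbitrary, the first statement follows.

Suppose $\ochi<0$ on a set of positive measure. Then $|D_\sigma f^n|$ decays exponentially and uniformly on some compact set $A$ of positive measure, so the spherical areas of the sets $f^n(A)$ are summable. For large $n_0$, the set $A\setminus\bigcup_{n\ge n_0}f^n(A)$ has positive measure, and its points never return to it from time $n_0$ on. So Lebesgue measure is not conservative.
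\end{proof}

\section{Univalence beyond the closest return}\label{sec:area}

From now on $f$ is an entire map of finite type. \emph{We assume, aiming for a contradiction, that $\nu$, $h$ and $E$ are as in Lemma~\ref{lem:guide} and that $E\subset J$.}

Fix a non-periodic point $x\in E$ which is a density point of $E$ and a point of approximate continuity of $h$. Call $n$ \emph{good} if $\frac12\le|Df^n(x)|\le2$. By \eqref{eq:h} and Birkhoff's theorem, applied to the sets $\{2^l\le h<2^{l+1}\}$, we can choose $x$ so that the good times have positive lower density. The \emph{rescaling} of a map $g$ at scale $r$ is the map $\zeta\mapsto(g(x+r\zeta)-x)/r$.

\begin{lem}\label{lem:limits}
Let $r_i\to0$, and let $F_i$ be the rescaling at scale $r_i$ of some iterate of $f$, followed by an affine map $A_i$. Suppose $F_i$ converges locally uniformly on a domain to a non-constant map $F$. Then $F$ is injective. If each $A_i$ is the identity, then $F$ is a Euclidean isometry.
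\end{lem}
\begin{proof}
If $F$ is not injective, it maps two disjoint small domains univalently onto the same disc. The rescaled copy of $E$ fills nearly all of both, so an iterate of $f$ identifies two points of $E$. This is impossible.

For the second statement, take a disc on which $F$ is univalent. Off a subset whose measure tends to zero, both $x+r_i\zeta$ and $x+r_iF_i(\zeta)$ are points of $E$ at which $h=h(x)+o(1)$. By \eqref{eq:h}, $|DF|\equiv1$.
\end{proof}

Let $X_0$ be a finite forward-invariant set with at least two points, and put
$$
X_n:=X_0\cup\bigcup_{j<n}f^j(\Sigma),\qquad Y_n:=f^{-n}(X_n).
$$
Let $\omega_n^*$ and $\omega_n$ be the densities of the hyperbolic metrics of $\ccc\setminus X_n$ and $\ccc\setminus Y_n$. Then $\omega_n=(\omega_n^*\circ f^n)|Df^n|$. The sets $X_n$ and $Y_n$ increase with $n$, hence so do both densities. The next lemma is our version of Ye's area argument.

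\begin{lem}\label{lem:area}
Let $A\subset E$ be a Borel set. Suppose each $z\in A$ has $f^n(z)\in A$ for at most $M$ values of $n\in[0,N)$. Then $\int_A\omega_N^2\,dm\le CM$, where $C$ depends only on $f$ and $X_0$.
\end{lem}
\begin{proof}
For $N\le j<2N$, injectivity on $E$ gives
$$
\int_A\omega_N^2\,dm\le\int_A\omega_j^2\,dm=\int_{f^j(A)}(\omega_j^*)^2\,dm\le\int_{f^j(A)}(\omega_{2N}^*)^2\,dm.
$$
Again by injectivity, no point lies in more than $M$ of these sets $f^j(A)$. By Gauss--Bonnet, the hyperbolic area of $\ccc\setminus X_{2N}$ is $2\pi(\#X_{2N}-1)\le CN$. Now sum over $j$.
\end{proof}

\begin{lem}\label{lem:univ}
There is a $\theta>0$ such that, if a disc $V$ misses $Y_n$ and $m(V\setminus E)<\theta\,m(V)$, then $f^n$ is univalent on $\frac12V$.
\end{lem}
\begin{proof}
Suppose $f^n(a_1)=f^n(a_2)$ with $a_1,a_2\in\frac12V$. Let $\pi:\D\to\ccc\setminus X_n$ be a universal covering with $\pi(0)=f^n(a_1)$. Let $\phi_i:V\to\D$ be the lift of $f^n$ with $\phi_i(a_i)=0$. It is an inverse branch of a universal covering of $\ccc\setminus Y_n$, so it is univalent. By Koebe's theorem,
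$$
2|D\phi_2(a_2)|=\omega_n(a_2)\ge2|D\phi_1(a_2)|\ge c|D\phi_1(a_1)|,
$$
and the same holds with the indices exchanged. So $\psi=\phi_2^{-1}\circ\phi_1$ maps a disc about $a_1$, of size comparable to $V$, univalently into $V$, with derivative bounded above and below. If $\theta$ is small, then $z$ and $\psi(z)$ both lie in $E$ for a positive measure set of $z$. Since $f^n\circ\psi=f^n$, these points are fixed by $\psi$. So $\psi$ is the identity and $a_1=a_2$.
\end{proof}

Let $r(N)$ be the largest radius for which $f^N$ is univalent on $B(x,r(N))$. It decreases to $0$. Indeed, any disc about $x$ contains a repelling periodic point, so some iterate of the disc contains two points with the same image. Set
$$
d(N):=\min\{|f^n(x)-x|:1\le n\le N,\ n\text{ good}\},
$$
with $\min\emptyset=\infty$.

\begin{prop}\label{prop:univ}
For each integer $K\ge1$, $d(N)/r(KN)\to0$ as $N\to\infty$.
\end{prop}
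\begin{proof}
Otherwise there are $\delta\in(0,1)$ and $N_i\to\infty$ such that $d(N_i)\ge\delta r_i$, where $r_i=r(KN_i)$. Write $N=KN_i$. For $t<1$, let
$$
A:=\{z\in E\cap B(x,tr_i):|h(z)/h(x)-1|<1/2\}.
$$
We claim that there is an $M$, independent of $t$, such that for large $i$ each $z\in A$ visits $A$ at most $M$ times during $[0,N)$. At each visit, $\frac12\le|Df^n(z)|\le2$ by \eqref{eq:h}. By the pigeonhole principle, if $M=M(K,\delta)$ is large, then among more than $M$ visits there are two, $n<n'<n+N_i$, with
$$
|f^{n'}(z)-f^n(z)|<\delta r_i/10,\qquad|Df^{n'}(z)/Df^n(z)-1|<\delta/10.
$$
The map $f^{n'-n}$ is univalent on $B(x,r_i)$. If this happens for infinitely many $i$, then by Koebe's theorem and Lemma~\ref{lem:limits} its rescalings subconverge on $\D$ to an isometry which moves $0$ by at most $\delta/5$. This contradicts $d(N_i)\ge\delta r_i$, and the claim follows. By Lemma~\ref{lem:area},
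\begin{equation}\label{eq:bounded}
\limsup_{i\to\infty}\int_A\omega_N^2\,dm\le CM\qquad\text{for every }t<1.
\end{equation}

Pass to a subsequence along which the sets $(Y_N-x)/r_i$ converge, in the local Hausdorff sense, to a closed set $Y$. Suppose $a\in\overline\D$ is a non-isolated point of $Y$. Given $l$, choose $a_1,\dots,a_l\in Y$ with $|a_1-a|<1$ and $0<|a_{j+1}-a|<|a_j-a|/2$. Consider the disjoint regions
$$
\{\zeta\in\D:|a_j-a|/2<|\zeta-a|<|a_j-a|\}.
$$
The $j$th has area at least $c|a_j-a|^2$. On it the rescaled hyperbolic density is eventually at least $c/|a_j-a|$, by comparison with a twice-punctured plane. If $t$ is close to $1$ and $i$ is large, the rescaled copy of $A$ fills at least half of each region. The integral in \eqref{eq:bounded} is then at least $cl$, which is false for large $l$.

So there is an $\eta>0$ such that $Y$ is finite in $U:=B(0,1+2\eta)$. Consider
$$
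F_i(\zeta):=\frac{f^N(x+r_i\zeta)-f^N(x)}{r_iDf^N(x)},
$$
which is univalent on $\D$. By Lemma~\ref{lem:univ}, each point of $U\setminus Y$ has a neighbourhood on which $F_i$ is univalent for all large $i$. By Koebe's theorem and connectedness, the $F_i$ are locally bounded on $U\setminus Y$, and hence on $U$ by the maximum principle. Any limit is injective on $U$, by Lemma~\ref{lem:limits}. So infinitely many $F_i$ are univalent on $B(0,1+\eta)$, contrary to the definition of $r_i$.
\end{proof}

\section{Closest returns are nearly translations}\label{sec:trans}

Let $q_1<q_2<\cdots$ be the times at which $d(\cdot)$ decreases, and set
$$
g_k:=f^{q_k},\qquad b_k:=g_k(x)-x.
$$
Then $|b_k|$ decreases strictly to $0$, and
\begin{equation}\label{eq:closest}
|f^n(x)-x|\ge|b_k|\qquad\text{for all good }n\text{ with }1\le n<q_{k+1}.
\end{equation}

In what follows $k\to\infty$, and $R$ denotes an arbitrary fixed constant. The terms $o(\cdot)$ and $O(\cdot)$ may depend on $R$, but are uniform in all other variables. We abbreviate
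$$
q:=q_{k+1},\qquad g:=g_{k+1},\qquad u(z):=g(z)-z.
$$
By Proposition~\ref{prop:univ}, for every $R$, the maps $f^n$ with $n\le2q$ are univalent on $B(x,R|b_k|)$ once $k$ is large. By Koebe's theorem, they are therefore asymptotically affine:
\begin{equation}\label{eq:affine}
D^2f^n/Df^n=o(1/|b_k|)\quad\text{on }B(x,R|b_k|),\qquad n\le2q.
\end{equation}
Since iterates commute,
\begin{equation}\label{eq:commute}
u(f^n(z))=f^n(z+u(z))-f^n(z).
\end{equation}

\begin{lem}\label{lem:disjoint}
There is a $c=c(R)>0$ such that, for large $k$, there are a number $A\neq0$ and a set $I$ of at least $cq$ times $j<q$ with the following properties. Each $j\in I$ satisfies $|Df^j(x)/A-1|<1/30$, and the sets $f^j(B(x,R|b_k|))$, $j\in I$, are pairwise disjoint.
\end{lem}
\begin{proof}
A definite proportion of the times $j<q$ are good and satisfy the first condition for a common $A$. Suppose $j<j'$ are two of these, with $|f^j(x)-f^{j'}(x)|\le|b_k|/4$. Let $\psi=f^{-j}\circ f^{j'}$, using the inverse branch of $f^j$ that sends $f^j(x)$ to $x$. By \eqref{eq:affine}, $\psi$ is asymptotically affine on $B(x,|b_k|)$, with $\frac12\le|D\psi(x)|\le2$ and $|\psi(x)-x|<|b_k|$.

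For a positive measure set of $z\in E$ we have $\psi(z)\in E$, and then $\psi(z)=f^{j'-j}(z)$ by injectivity. So $\psi=f^{j'-j}$, contradicting \eqref{eq:closest}. Thus the points $f^j(x)$ are $|b_k|/4$-separated. The sets $f^j(B(x,R|b_k|))$ have diameter $O(|b_k|)$, so a definite proportion of them are pairwise disjoint.
\end{proof}

Define
$$
\mu(t):=\max_{|\zeta|=e^t}|u(x+|b_k|\zeta)|,\qquad\xi_k(\zeta):=\frac{u(x+|b_k|\zeta)}{\mu(0)}.
$$

\begin{lem}\label{lem:field}
Every subsequence of $(\xi_k)$ has a further subsequence which converges locally uniformly on $\ccc$ to a non-zero affine function.
\end{lem}
\begin{proof}
By \eqref{eq:affine} and Lemma~\ref{lem:limits}, we may assume that the rescalings of $g$ at scale $|b_k|$ converge to an isometry. If it is not the identity, we are done. So assume $u=o(|b_k|)$ and $Du=o(1)$ on $B(x,R|b_k|)$.

The function $v=\log\mu$ is convex. Let $v'$ be its right derivative. We claim that, for each $t_0$, $v'(t_0)$ is bounded in $k$. Suppose instead that $v'(t_0)\to\infty$ along a subsequence.

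We first argue as in Wiman--Valiron theory (\cite{Hayman}). Put $L=v'(t_0)^{1/4}$ and $t_{i+1}=t_i+2L/v'(t_i)$. As long as $v'(t_{i+1})>(1+L^{-2})v'(t_i)$, the $t_i$ remain below $t_0+1/2$, so this inequality must eventually fail. At the first failure, put $\kappa=v'(t_i)$ and $t=t_i+L/\kappa<t_0+1$. Then
$$
|v(t+s/\kappa)-v(t)-s|\le1/L\qquad\text{for }|s|\le L.
$$
Let $\zeta_0$ realise the maximum $\mu(t)$, and put
$$
\chi(w):=x+|b_k|\zeta_0e^{w/\kappa},\qquad u_0:=u(\chi(0)).
$$
The functions $u\circ\chi/u_0$ equal $1$ at $0$, and on compact sets their moduli are at most $e^{\Re w+o(1)}$. By Liouville's theorem they converge to $e^w$.

Let $\chi_j=f^j\circ\chi$ for $j<q$, and let $\sigma=u_0/D\chi(0)$. By \eqref{eq:affine}, \eqref{eq:commute} and Cauchy's estimate, locally uniformly in $w$,
$$
u(\chi_j(w))=(1+o(1))\,Df^j(x)\,u_0e^w,\qquad Du(\chi_j(w))=(1+o(1))\,\sigma e^w.
$$
Taking $j=0$ shows that $\sigma\to0$. Choose $w_0\in i[-\pi,\pi]$ with $\sigma e^{w_0}<0$. Let $A$ and $I$ be given by Lemma~\ref{lem:disjoint} for $R=e^{t_0+2}$, and put $a=Au_0e^{w_0}$.

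Fix an integer $\Lambda$. For large $k$, each $j\in I$ and each $1\le l\le\Lambda$, the equation $u(\chi_j(w))=a$ has a solution within $1/10$ of $w_0+2\pi il$. At the corresponding point $\chi_j(w)$, the number $Du$ is small and its argument is within $\pi/4$ of $\pi$. Hence $|1+Du|<1$ there. We obtain $cq\Lambda$ distinct attracting fixed points of the entire map $g-a$. But $g-a$ has at most $q\,\#\Sigma$ singular values. For large $\Lambda$ this is a contradiction, and the claim is proved.

By the claim, a subsequence of $(\xi_k)$ converges to an entire function $\xi$ with $\max_{\overline\D}|\xi|=1$. The rescaling of $g$ is $\zeta\mapsto\zeta+\delta_k\xi_k(\zeta)$, where $\delta_k=\mu(0)/|b_k|\to0$. For small $s>0$, its $\lfloor s/\delta_k\rfloor$th iterate converges on $\D$ to the time-$s$ map of the vector field $\xi$, by convergence of Euler's method. By Lemma~\ref{lem:limits}, these maps are isometries. So $\xi$ is affine.
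\end{proof}

\begin{prop}\label{prop:trans}
On $B(x,R|b_k|)$ we have $u=(1+o(1))b_{k+1}$ and $Du=o(|b_{k+1}/b_k|)$.
\end{prop}
\begin{proof}
Since $u(x)=b_{k+1}$, it suffices to show that the limits in Lemma~\ref{lem:field} are constant. If one is not, there is an $L$ such that, for infinitely many $k$, $g_{k+1}$ has a fixed point $\alpha\in B(x,L|b_k|)$.

By Lemma~\ref{lem:field}, there is a $k_0$ such that, for $k\ge k_0$, $g_{k+1}$ has at most one fixed point in $B(x,(3L+1)|b_k|)$. The point $g_k(\alpha)$ is fixed by $g_{k+1}$, and for $k_0$ large it lies in this disc, by \eqref{eq:affine}. So $\alpha$ is a fixed point of $g_k$, and it lies in $B(x,L|b_{k-1}|)$. Descending inductively, $\alpha$ is fixed by $g_{k_0}$. Thus fixed points of $g_{k_0}$ accumulate at $x$, contradicting $b_{k_0}\ne0$.
\end{proof}

\section{Closed curves}\label{sec:curves}

We keep the notation $q,g,u$, and add
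$$
p:=q_k,\qquad Q:=q_{k+2},\qquad T=T_k:=|b_k/b_{k+1}|>1.
$$
The function $\Phi(z):=\int_x^zdz/u$ is univalent on $B(x,R|b_k|)$, by Proposition~\ref{prop:trans}. Its inverse satisfies $\varphi(\zeta)=x+(1+o(1))b_{k+1}\zeta$ for $|\zeta|\le RT$. Put $\varphi_j:=f^j\circ\varphi$. We refer to these objects as those of \emph{level $k$}. By Proposition~\ref{prop:trans}, \eqref{eq:affine} and \eqref{eq:commute}, for $|\zeta|\le RT$ and $j\le2q$,
\begin{gather}
D\varphi_j=(1+o(1/T))\,u\circ\varphi_j,\qquad D^2\varphi_j/D\varphi_j=o(1/T),\label{eq:a}\\
g(\varphi(\zeta))=\varphi(\zeta+1+o(1/T)).\label{eq:b}
\end{gather}
In particular, for $1\le l\le RT$ we have $g^l(\varphi(\zeta))=\varphi(\zeta+l+o(1))$ and $Dg^l(\varphi(\zeta))=1+o(1)$.

Call $n$ a \emph{return} if $0<n<q$ and $\varphi_n(\zeta_1)=\varphi(\zeta_2)$ for some $|\zeta_1|,|\zeta_2|\le RT$. In that case \eqref{eq:a} shows that $Df^n=1+o(1)$ on $B(x,R|b_k|)$ and that $D(\Phi\circ\varphi_n)=1+o(1/T)$. Hence
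\begin{equation}\label{eq:c}
\varphi_n(\zeta)=\varphi(\zeta+s+o(1))\quad\text{for }|\zeta|\le RT,\qquad\text{where }s:=\Phi(f^n(x)).
\end{equation}
We call $s$ the \emph{shift} of $n$. It satisfies $s=\zeta_2-\zeta_1+o(1)=O(T)$. The time $p$ is a return, and we denote its shift by $\tau=\tau_k$. Set $\tau':=\Phi(f^Q(x))$. Then
$$
\tau=(1+o(1))\,b_k/b_{k+1},\qquad\tau'=(1+o(1))\,b_{k+2}/b_{k+1}=(1+o(1))/\tau_{k+1}.
$$

\begin{lem}\label{lem:arith}
There is an integer $m_0$ such that the following hold for large $k$.
\begin{enumerate}[(i)]
\item If $n$ is a return with shift $s$, then $q-n$ is a return with shift $1-s+o(1)$. Both $|s|$ and $|s-1|$ are at least $(1-o(1))T$, and $|qs-n|\ge qT/5$.
\item $Q\ge Tq/10$.
\item $|b_{k+m_0}|\le|b_k|/2$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We have $\varphi_{q-n}(s)=g(x)=\varphi(1+o(1))$, which gives the first statement. Returns are good times, so \eqref{eq:closest} gives the bounds on $|s|$ and $|s-1|$. If $|s-n/q|<T/5$, then $n/q>4/5-o(1)$, and so $|s-1|<2T/5+o(1)$. This is a contradiction.

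(ii) If not, then $T>10$ and $Q=lq+j$ with $1\le l\le T/10$ and $0\le j<q$. We have $\varphi_j(l+o(1))=\varphi(\tau')$ and $|\tau'|\le1+o(1)$. If $j>0$, it is a return whose shift has modulus less than $T/2$, contrary to (i). If $j=0$, then $l\ge2$ and $\tau'=l+o(1)$, which is also impossible.

(iii) Otherwise, if $m_0$ is large, there are $k\le l<l'\le k+m_0$ with $|b_l-b_{l'}|<|b_k|/10$ and $|b_{l'}|>|b_k|/2$. At level $l'-1$, the time $q_l$ is then a return with $|s-1|\le1/5+o(1)$, contrary to (i).
\end{proof}

Let $n$ be a return with shift $s$, and let $|\zeta_0|\le3$. We construct a cycle $\gamma(n,\zeta_0)$, that is, a finite sum of oriented closed curves. Put
$$
a:=\frac{s+1}{n+q},\qquad e:=\frac{qs-n}{n+q}=s-na=qa-1,
$$
so that $T/10\le|e|=O(T)$. For $0\le j<n+q$, let $\zeta_j:=\zeta_0-ja$ and $v_j:=\varphi_j(\zeta_j)$. By \eqref{eq:c} and \eqref{eq:b},
\begin{align*}
v_{j+n}&=\varphi_j(\zeta_j+e+o(1))\qquad(0\le j<q),\\
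v_{j+q}&=\varphi_j(\zeta_j-e+o(1))\qquad(0\le j<n).
\end{align*}
Join $v_j$ to $v_{j+n}$ for $j<q$, and $v_{j+q}$ to $v_j$ for $j<n$, in each case by the $\varphi_j$-image of a straight segment. Each vertex begins one link and ends one link, so the links form a cycle. By \eqref{eq:a}, its tangent vector at any point $w$ is
\begin{equation}\label{eq:tangent}
(1+o(1/T))\,e\,u(w).
\end{equation}

Write $e_k$ for the value of $e$ when $n=p$, and put
$$
e':=\frac{Q-q\tau'}{q+Q}.
$$
Then $e'/\tau'=(1+o(1))e_{k+1}$, so $1/11\le|e'|\le2$ for large $k$.

\begin{lem}\label{lem:cross}
For every return $n$, we have $\sin\arg(e'/e)=o(1/T)$.
\end{lem}
\begin{proof}
We construct a second cycle, following the returns of the next level. Put $a'=(1+\tau')/(q+Q)$, so that
$$
e'=1-qa'=Qa'-\tau',\qquad qa'=O(1/T),
$$
the last by Lemma~\ref{lem:arith}(ii). For $0\le j<q+Q$, let $w_j:=f^j(\varphi((Q-j)a'))$. Let $\gamma'$ be the polygonal cycle which joins $w_j$ to $w_{j+q}$ for $j<Q$, and $w_{j+Q}$ to $w_j$ for $j<q$, by Euclidean segments. We claim that the link which begins at a vertex $w$ is given by the vector
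\begin{equation}\label{eq:link}
(e'+o(1/T))\,u(w).
\end{equation}

Let $j<Q$ and $\psi=f^j\circ\varphi$. By \eqref{eq:affine} at level $k+1$ and \eqref{eq:commute}, $\psi$ is asymptotically affine on $B(0,R)$, and $u\circ\psi=(1+o(1))D\psi$ there. By Cauchy's estimate, the logarithmic derivative of $u\circ\psi$ is $o(1)$. So the point $y=\psi((Q-j-q)a')$ satisfies
$$
y-w_j=-(1+o(1))\,qa'\,u(w_j),\qquad u(y)=(1+o(1/T))\,u(w_j).
$$
Since $w_{j+q}=y+u(y)$, this gives \eqref{eq:link} for links of the first kind.

Now let $j<q$. By Proposition~\ref{prop:trans} at level $k+1$, the map $\Phi\circ f^Q\circ\varphi$ has derivative $1+o(1)$ on $B(0,R)$. As $ja'=O(1/T)$,
$$
w_{j+Q}=\varphi_j(\tau'-ja'+o(1/T)),\qquad w_j=\varphi_j(Qa'-ja').
$$
With \eqref{eq:a}, this gives \eqref{eq:link} for links of the second kind. These descriptions also show that $u$ is constant along each link, up to a factor $1+o(1)$.

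Let $\gamma=\gamma(n,Qa')$, which has the vertex $w_0$ in common with $\gamma'$. Suppose the link of $\gamma'$ beginning at $w$ meets $\gamma$ at a point $y=\varphi_i(\zeta)$, where $i<q$ and $\zeta=O(T)$. The length of the link is $O(|u(y)|)=O(|D\varphi_i(\zeta)|)$. So $w=\varphi_i(\zeta+O(1))$, and \eqref{eq:a} gives $u(w)=(1+o(1/T))u(y)$. By \eqref{eq:tangent} and \eqref{eq:link}, the angle from $\gamma$ to $\gamma'$ at every point of intersection is therefore $\arg(e'/e)+o(1/T)$.

Suppose $|\sin\arg(e'/e)|\ge\eta/T$ for some fixed $\eta>0$ and arbitrarily large $k$. Then the cycles cross at $w_0$, and all their intersections are transverse and have the same sign. After a small generic translation of $\gamma'$, there is still a crossing, no crossing is at a vertex, and the signs are unchanged. But two cycles in the plane have intersection number zero.
\end{proof}

\begin{prop}\label{prop:parallel}
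The shift $s$ of every return satisfies $\Im s=o(1)$. Moreover, $Q\le3Tq$ for large $k$.
\end{prop}
\begin{proof}
Let $\theta_k:=|\Im e_k|/|e_k|\le1$. By Lemma~\ref{lem:cross} with $n=p$,
$$
|\Im e'|/|e'|=\theta_k+o(1/T_k).
$$
Direct computation gives
$$
\frac{|\Im(e'/\tau')|}{|e'/\tau'|}=\frac Q{q|\tau'|}\cdot\frac{|\Im e'|}{|e'|}.
$$
The left-hand side is $\theta_{k+1}+o(1)$. Hence
$$
\theta_{k+1}=(1+o(1))\,\frac Qq\,T_{k+1}\,\big(\theta_k+o(1/T_k)\big)+o(1).
$$

Suppose $T_k\theta_k\ge\eta>0$ along a subsequence. By Lemma~\ref{lem:arith}(ii), $\theta_{k+1}\ge\eta/11$ for large $k$ in this subsequence. Applying the recursion repeatedly, with $Q/q\ge1$, we get for each fixed $l\ge2$
$$
\theta_{k+l}\ge(1-o(1))\frac\eta{11}\,T_{k+2}\cdots T_{k+l}=(1-o(1))\frac\eta{11}\,\frac{|b_{k+2}|}{|b_{k+l+1}|}.
$$
For large $l$ this exceeds $1$, by Lemma~\ref{lem:arith}(iii). So $\theta_k=o(1/T)$, and hence $\Im e'=o(1/T)$. For an arbitrary return, Lemma~\ref{lem:cross} now gives $\Im e=o(|e|/T)=o(1)$, that is, $\Im s=o(1)$.

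In particular, $\Im\tau=o(1)$. Let $l\ge1$ be an integer nearest to $|\tau|$. If $\Re\tau<0$, put $n=lq+p$, and otherwise put $n=(l-1)q+(q-p)$. By \eqref{eq:b}, \eqref{eq:c} and Lemma~\ref{lem:arith}(i), $n$ is good and $|\Phi(f^n(x))|\le1/2+o(1)$. So $|f^n(x)-x|<|b_{k+1}|$, and therefore $Q\le n\le(l+1)q\le3Tq$.
\end{proof}

\section{Proof of Main Theorem}

We first obtain the contradiction sought since Section~\ref{sec:area}.

\begin{prop}\label{prop:fatou}
For all large $k$, the disc $B(x,4|b_k|)$ contains a disc of radius $|b_k|/2$ which lies in the Fatou set.
\end{prop}
\begin{proof}
At level $k$, define the rectangle
$$
\cR_k:=\Big\{\zeta:\ |\Re\zeta|\le4\sum_{i\ge k}\frac{|b_i|}{|b_{k+1}|},\quad|\Im\zeta|\le\frac1{20m_0}\sum_{i>k}\frac{|b_i|}{|b_{k+1}|}\Big\}
$$
and the tube $\cT_k:=\bigcup_{0\le j<q}\varphi_j(\cR_k)$, which is compact. By Lemma~\ref{lem:arith}(iii), the half-length of $\cR_k$ lies between $4T+4$ and $8m_0T$. Its half-width lies between $1/(20m_0)$ and $1/10$.

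We show that the tubes are nested. By Proposition~\ref{prop:parallel}, $\tau_{k+1}$ is asymptotically real. So the change from the coordinate of level $k+1$ to that of level $k$ has the form
\begin{equation}\label{eq:change}
\zeta\mapsto\pm\zeta/T_{k+1}+o(1),\qquad|\zeta|\le RT_{k+1}.
\end{equation}
Any $n<Q$ can be written as $n=lq+j$ with $l\le3T$ and $j<q$, and then $f^n(\varphi(\zeta))=\varphi_j(\zeta+l+o(1))$. The half-length and half-width of $\cR_k$ exceed those of $\cR_{k+1}/T_{k+1}$ by $4T$ and $1/(20m_0)$ respectively. Hence $\cT_{k+1}\subset\cT_k$ for large $k$.

Let $\gamma_k$ be the cycle $\gamma(p,0)$ of level $k$. Its links are images, under maps $\varphi_j$ with $j<q$, of segments on which $|\Re\zeta|\le3T+2$ and $\Im\zeta=o(1)$. With \eqref{eq:b}, this shows that
\begin{equation}\label{eq:tube}
f^n(\gamma_k)\subset\cT_k\qquad\text{for }0\le n\le q_{k+1}.
\end{equation}

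The two sides of the tube near $x$ are the connected open sets
$$
V_k^\pm:=\varphi\big(\{\zeta:|\zeta|<3T,\ \pm\Im\zeta>1/5\}\big).
$$
They miss $\cT_k$. Indeed, if $\varphi_j(\zeta_1)=\varphi(\zeta_2)$ with $\zeta_1\in\cR_k$, $|\zeta_2|<3T$ and $j<q$, then $j$ is zero or a return. So $\Im\zeta_2=\Im\zeta_1+o(1)$, by Proposition~\ref{prop:parallel}. Applying \eqref{eq:change} at $\zeta=\pm iT_{k+1}$, we see that one of $V_{k+1}^\pm$ meets $V_k^+$ and the other meets $V_k^-$.

The cycle $\gamma_k$ has different winding numbers on $V_k^+$ and $V_k^-$. To see this, join the two sets by the $\varphi$-image of a vertical segment which crosses the first link of $\gamma_k$ and avoids the vertices. This arc has tangent vector $iu$. By \eqref{eq:tangent}, and since $\Im e_k=o(1)$, all its crossings with $\gamma_k$ have the same sign.

Now fix a large $k$ and let $l\ge k$. The cycle $\gamma_l$ lies in $\cT_l$, so it misses $V_i^\pm$ for all $k\le i\le l$. These sets form two connected chains, each joining one of $V_l^\pm$ to one of $V_k^\pm$. So $\gamma_l$ has different winding numbers on $V_k^+$ and $V_k^-$. Thus one of these two sets, call it $V$, lies in a bounded component of $\ccc\setminus\gamma_l$ for infinitely many $l$. Given $n$, choose such an $l$ with $q_{l+1}\ge n$. By the maximum principle and \eqref{eq:tube},
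$$
\sup_V|f^n|\le\max_{\gamma_l}|f^n|\le\max_{w\in\cT_k}|w|.
$$
So $V$ lies in the Fatou set. It is contained in $B(x,4|b_k|)$ and contains a disc of radius $|b_k|/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
The set $\{z\in J:\ochi(z)\le0\}$ is invariant up to a null set. If it has positive $\nu$-measure, replace $\nu$ by its normalised restriction to this set. Lemma~\ref{lem:guide} then provides a set $E$, which we may take inside $J$, as assumed in Section~\ref{sec:area}. The point $x$ chosen there is a density point of $J$. This contradicts Proposition~\ref{prop:fatou}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
We have $\ochi\le0$ at Lebesgue almost every point of $J$. For exponential maps this is Theorem~\ref{thm:neg}. For polynomials it follows from \cite[Section~3]{LPS}, where it is shown that a point of $J$ with positive upper Lyapunov exponent is not a Lebesgue density point of $J$. By Theorem~\ref{thm:pos}, every acip $\nu$ therefore has $\nu(J)=0$.

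By Poincar\'e recurrence, $\nu$-almost every point is recurrent, and it is not periodic since periodic points are countable. A recurrent point of the Fatou set lies in a periodic component. Among periodic components, only Siegel discs contain non-periodic recurrent points. So $\nu$ is carried by the cycles of Siegel discs. Conversely, normalised area in the linearising coordinate of a Siegel disc, averaged along its cycle, is an acip.
\end{proof}

\end{document}
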